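\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Span}{\operatorname{Span}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Pro}{\operatorname{Pro}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Vect}{\operatorname{Vect}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\hK}{\widehat{K}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bK}{\mathbf{K}}

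\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Duality outside the $K(n)$-local category]{Duality for finite
groups and groupoids outside the $K(n)$-local category}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $G$ be a finite $p$-group. Two representations $V$ and $W$ of $G$
can be paired by taking the dimension of $(V\otimes W)^G$.
Strickland~\cite[Theorem 8.7]{St} showed that this is the height one
case of a general phenomenon: for any finite groupoid $G$, the
spectrum $L_{K(n)}\Sigma^\infty BG_+$ is a Frobenius object in the
$K(n)$-local category, and every functor of finite groupoids has a
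transfer. One can also pair two finite $G$-sets by counting the orbits
in their product, and Yuan~\cite{Yu} showed that this comes from a
coherent system of transfers on the $p$-complete sphere. We will see
that counting only the \emph{free} orbits gives another such system,
and that this one cannot be extended to $K(\Z/p,2)$. By pursuing this
example we find the exact range of the universal form of Strickland's
theorem, and we show that the duality holds over connective ring
spectra at every height, including infinity.

Strickland's theorem has been extended in several ways.
Kuhn~\cite{Ku} proved the underlying Tate vanishing in the
$T(n)$-local category. Hopkins and Lurie~\cite{HL} replaced groupoids
by $\pi$-finite spaces, and Carmeli, Schlank and Yanovski~\cite{CSY1}
did both at once. In their language, a category with this duality for
$m$-truncated $\pi$-finite spaces is \emph{$m$-semiadditive}, so
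groupoids are the case $m=1$. By work of Harpaz~\cite{Ha} there is a
universal $p$-complete stable example $\CU_m$. Strickland's Frobenius
objects, for all $n$ at once, are the images of Frobenius objects $LX$
in $\CU_1$.

This work led to three conjectures. The first says that the case of
groupoids implies all the others: every stable, $p$-local, presentable,
$1$-semiadditive category should be
$\infty$-semiadditive~\cite[Conjecture 1.1.5]{CSY1}. This is known
under a chromatic boundedness hypothesis~\cite[Theorem E]{CSY2}. The
second says that the universal $\infty$-semiadditive stable category
$\CZ_n$ of height $n$ is the $T(n)$-local category. Yuan's example
disproves this for $n=1$, and Subramanian~\cite{Su} has given further
examples of height one. The third, due to Schlank and recorded
in~\cite{My}, repairs the second by also asking for Fourier transforms
in the sense of~\cite{BCSY}. We disprove the first at every level $m$,
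the second at every height $n\geq 1$, and the third at height two.

In Section~\ref{sec-spans} we recall the categories $\CU_m$, and in
Section~\ref{sec-free} we collect some facts about free commutative
monoids. Section~\ref{sec-segal} contains our main tool, a Segal
conjecture in which both source and target may have higher homotopy
groups. For a $p$-finite space $X$ and a $\pi$-finite space $Z$ it gives
a $p$-adic equivalence
\[ F(\Sigma^\infty X_+,\Sigma^\infty Z_+)\simeq
   \bigvee_Y\Sigma^\infty\bigl(\Map(Y,Z)_{h\Aut(Y/X)}\bigr)_+, \]
where $Y$ runs over the connected coverings of $X$. In
Section~\ref{sec-burnside} we use this to construct objects of $\CU_m$,
following the pattern of Yuan's construction. In
Section~\ref{sec-range} we prove that for a $\pi$-finite space $X$, the
object $LX\in\CU_m$ is Frobenius if and only if $X$ has the same mod
$p$ homology as its $m$'th Postnikov section. Thus $\CU_m$ is never
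$(m+1)$-semiadditive, and Strickland's restriction to groupoids is
sharp in $\CU_1$. In Section~\ref{sec-heights} we construct, for
$1\leq n\leq\infty$, a ring of height $n$ over which every $\pi$-finite
space is self-dual, and which contains the $p$-complete sphere as a
retract. In Section~\ref{sec-two} we show that Strickland's height two
duality is already defined over the $p$-completion of
$\Sigma^\infty K(\Z,3)_+$, and that this ring has Fourier transforms.
Section~\ref{sec-warnings} lists some things that we do not prove.

\section{Spans and Frobenius objects}
\label{sec-spans}

Fix a prime $p$. Categories are $\infty$-categories, and limits,
colimits and fibres are taken in that sense. We work in the category
$\Sp_p$ of $p$-complete spectra, with unit $\hS$, and we write $PZ$ for
the $p$-completion of $\Sigma^\infty Z_+$. We write $1$ for the point,
$B^kC_p$ for $K(\Z/p,k)$, and $\tau_mX$ for the $m$'th Postnikov
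section of $X$.

A space is \emph{$\pi$-finite} if it has finitely many components and
finitely many nontrivial homotopy groups, all finite. It is
\emph{$p$-finite} if in addition these groups are $p$-groups. We use
two standard consequences of obstruction theory without comment.
Firstly, a fibration with $\pi$-finite base and $\pi$-finite (or
$p$-finite) fibres has a $\pi$-finite (or $p$-finite) space of
sections. Secondly, there are only finitely many connected
$\pi$-finite homotopy types with given homotopy groups. Let $\CP_m$ be
the category of $m$-truncated $p$-finite spaces, and $\CP_\infty$ the
category of all $p$-finite spaces.

\begin{definition}
 For $1\leq m\leq\infty$, let $\CU_m$ be the category of functors
 $M\colon\Span(\CP_m)\to\Sp_p$ which satisfy the \emph{Segal
 condition}: restriction to points gives an equivalence
 $M(X)\to M(1)^X$ for all $X\in\CP_m$. A map $f\colon X\to X'$ gives a
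 restriction $f^*\colon M(X')\to M(X)$ and a transfer
 $f_!\colon M(X)\to M(X')$. We put $UM=M(1)$, and write $|X|$ for the
 endomorphism of $M$ given by the span $1\leftarrow X\to 1$.
\end{definition}

The following facts come from~\cite{Ha}, \cite[Theorem 3.2.6 and
Section 5.3]{CSY2} and~\cite[Section 4]{BMS}; there is a summary
in~\cite[Section 2]{Yu}.

\begin{proposition}\label{prop-U}
 \begin{itemize}
  \item[(a)] The category $\CU_m$ is stable and presentably symmetric
   monoidal. The functor $U$ preserves limits and reflects
   equivalences. A lax symmetric monoidal functor satisfying the Segal
   condition is a commutative ring in $\CU_m$.
  \item[(b)] The category $\CU_m$ is $m$-semiadditive, and its
   integration maps induce the transfers $f_!$. It is initial among
   stable, presentably symmetric monoidal, $m$-semiadditive categories
   with $p$-complete mapping spectra.
  \item[(c)] For any space $X$, let $LX\in\CU_m$ be the colimit over $X$
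   of the unit object. This extends to a symmetric monoidal functor on
   spans of $m$-truncated $\pi$-finite spaces. For $X\in\CP_m$ the
   spectrum of maps $LX\to M$ is $M(X)$, naturally for spans.
  \item[(d)] For $n>0$, every $T(n)$-local spectrum (or commutative
   ring spectrum, or map of these) has an essentially unique lift to a
   $T(n)$-locally valued object (or ring, or map) in $\CU_m$. \qed
 \end{itemize}
\end{proposition}

A \emph{Frobenius object}, as in~\cite[Section 3]{St}, is an object of
the homotopy category with a commutative ring structure $(\eta,\mu)$
and a cocommutative coring structure $(\epsilon,\psi)$ such that
$\psi\mu=(1\wedge\mu)(\psi\wedge 1)$. It is self-dual under the inner
product $\epsilon\mu$. The maps $1\leftarrow X\to X^2$ and their
reverses make $X$ a Frobenius object in spans. Thus $LX$ is a Frobenius
object whenever $X$ is $m$-truncated and $\pi$-finite. If $X$ is a
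groupoid, then the image of $LX$ in the $K(n)$-local category is
Strickland's Frobenius object, because in both cases the product is the
transfer of the diagonal, and a product has at most one unit.

\begin{definition}[{\cite[Section 3.1]{CSY2}}]
 Let $v$ be a natural endomorphism of the identity functor. An object
 $M$ is \emph{$v$-complete} if it receives no nontrivial maps from
 objects on which $v$ is invertible. We say that $M\in\CU_\infty$ has
 \emph{height $n$} if it is $|B^kC_p|$-complete for all $k<n$, and
 $|B^nC_p|$ is invertible on $M$. For $n=\infty$ we omit the second
 condition. We write $\CZ_n$ for the category of objects of height $n$.
\end{definition}

Note that $M$ is $v$-complete if the tower
$M\xleftarrow{v}M\xleftarrow{v}\dotsb$ has limit zero. For
$0<n<\infty$, the category $\CZ_n$ is the universal category of height
$n$ of~\cite[Theorem F]{CSY2}.

\section{Free monoids}
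\label{sec-free}

By a \emph{monoid} we mean an $E_\infty$ monoid in spaces. We write
$KN$ for the $p$-completion of the group completion spectrum of $N$.
The free monoid on $Z$ is $\Fr Z=\coprod_kZ^k_{h\Sigma_k}$, the space
of finite sets mapping to $Z$, and $K\Fr Z=PZ$. The components of $Z$
are called the \emph{atoms} of $\Fr Z$. They are the indecomposable
elements of $\pi_0\Fr Z$, so $\Aut(\Fr Z)=\Aut(Z)$. Thus a diagram of
free monoids indexed by a space is obtained by applying $\Fr$ to a
diagram of spaces.

\begin{lemma}\label{lem-limit}
 Let $Z$ be a diagram of spaces indexed by $X\in\CP_\infty$, with total
 space $E\to X$. Then $\lim_X\Fr Z=\Fr D(X,Z)$, where
 \[ D(X,Z)=\coprod_Y\Map_X(Y,E)_{h\Aut(Y/X)} \]
 and $Y$ runs over the isomorphism classes of nonempty connected
 coverings of components of $X$. If the values of $Z$ are $\pi$-finite
 or $p$-finite, then so is $D(X,Z)$.
\end{lemma}
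\begin{proof}
 A point of the limit is a finite covering $Y\to X$ with a map $Y\to E$
 over $X$. Addition is disjoint union, and $Y$ splits uniquely into
 components. For the last claim, note that there are finitely many
 connected coverings, and that each $\Aut(Y/X)$ is a $p$-group.
\end{proof}

We will need to deal with infinitely many atoms at once.

\begin{definition}
 A map of free monoids is \emph{proper} if each atom of the target
 occurs in the images of only finitely many atoms of the source. Let
 $\CF$ be the category of proper maps between monoids $\Fr Z$ for which
 every component of $Z$ is $\pi$-finite. It is symmetric monoidal, with
 $\Fr Z\otimes\Fr Z'=\Fr(Z\times Z')$. Let $\CF_0$ be the full
 subcategory of monoids with finitely many atoms. For a set $T$ of
 atoms, we write $Z_T$ for the union of the corresponding components.
\end{definition}

\begin{lemma}\label{lem-hK}
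 There is a lax symmetric monoidal functor $\hK\colon\CF\to\Sp_p$ with
 \[ \hK\Fr Z=\lim_{T\text{ finite}}PZ_T=\prod_{c\in\pi_0Z}PZ_c. \]
 Each component of a map $\hK f$ factors through a finite subproduct,
 on which it is given by $Kf$.
\end{lemma}
\begin{proof}
 Let $N\in\CF_0$. A map $\Fr Z\to N$ is proper if and only if it sends
 all but finitely many atoms to the zero component, which is
 contractible. Thus
 \[ \Map_\CF(\Fr Z,N)=\colim_T\Map_\CF(\Fr Z_T,N), \]
 where the colimit is formed using the projections between the monoids
 $\Fr Z_T$. So the restricted Yoneda functor gives a functor
 $\CF\to\Pro(\CF_0)$. As a functor on $\CF^{\mathrm{op}}$ it is lax
 symmetric monoidal for Day convolution. The structure maps are
 equivalences, because sets of the form $T\times T'$ are cofinal among
 the finite sets of atoms of a tensor product. We now apply the
 symmetric monoidal functor $\Pro(K)$, followed by the lax symmetric
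 monoidal functor $\lim\colon\Pro(\Sp_p)\to\Sp_p$.
\end{proof}

\section{The Segal conjecture}
\label{sec-segal}

\begin{theorem}\label{thm-segal}
 Let $Z$ be a diagram of $\pi$-finite spaces indexed by a $p$-finite
 space $X$. Then the canonical map
 \[ \sigma\colon PD(X,Z)=K(\lim_X\Fr Z)\longrightarrow\lim_XPZ \]
 is an equivalence.
\end{theorem}

For $X=BG$ and $Z=1$ this is Carlsson's theorem~\cite{Ca}, and for
$X=BG$ and $Z=BH$ it is due to Lewis, May and McClure~\cite{LMM}. For
$X$ simply connected and $Z=1$ it is a theorem of Lee
(see~\cite[Section 1.1]{Yu}). A different generalisation, to smash
powers indexed by arbitrary finite groups, is proved in~\cite{BR,Ni}.
We use none of these results. The only form of the Segal conjecture
that we need is the theorem of Lun{\o}e-Nielsen and
Rognes~\cite{LNR}, as stated in~\cite[Theorem III.1.7]{NS}: for a
bounded below spectrum $T$, the Tate diagonal
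$T\to(T^{\wedge p})^{tC_p}$ is a $p$-completion. We combine this with a
convergence theorem in the tradition of~\cite{Bo,Dw}. We write $C^*$
for mod $p$ cochains.

\begin{lemma}\label{lem-cochains}
 Suppose that we have a cone $Z\to Z_i$ on a diagram of spaces, that
 all these spaces have mod $p$ cohomology of finite type, and that
 $\colim_iC^*Z_i\to C^*Z$ is an equivalence. Then $PZ\to\lim_iPZ_i$ is
 an equivalence.
\end{lemma}
\begin{proof}
 By dualising, we see that $T\wedge Z_+\to\lim_iT\wedge(Z_i)_+$ is an
 equivalence when $T=H\Fp$. It is therefore an equivalence when $T$ is
 a Postnikov section of the mod $p$ Moore spectrum. Suspension spectra
 are connective, so we can pass to the limit and take $T$ to be the
 Moore spectrum itself.
\end{proof}

\begin{lemma}\label{lem-tot}
 If $Z^\bullet$ is a cosimplicial object of $\CP_d$ for some
 $d<\infty$, then the map $P\Tot Z^\bullet\to\Tot PZ^\bullet$ is an
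 equivalence.
\end{lemma}
\begin{proof}
 A finite $p$-group acts nilpotently on any finite $\Fp$-vector space.
 Dwyer's convergence theorem for the Eilenberg--Moore spectral
 sequence~\cite{Dw} therefore shows that $C^*$ carries pullbacks of
 $p$-finite spaces to pushouts of $E_\infty$ algebras over $\Fp$. It
 thus carries finite limits to colimits. This applies to the partial
 totalisations $\Tot_sZ^\bullet$, which are limits over punctured cubes,
 and which agree with $\Tot Z^\bullet$ for $s>d$. Taking the colimit
 over $s$, we find that $C^*\Tot Z^\bullet$ is the geometric realisation
 of $C^*Z^\bullet$ in algebras, and hence also in modules. Now apply
 Lemma~\ref{lem-cochains}.
\end{proof}

Say that $X\in\CP_\infty$ is \emph{good} if $\sigma$ is an equivalence
for every diagram of \emph{$p$-finite} spaces indexed by $X$. Finite
sets are clearly good.

\begin{lemma}\label{lem-extension}
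 If $f\colon X\to X'$ has good base and good fibres, then $X$ is good.
\end{lemma}
\begin{proof}
 By Lemma~\ref{lem-limit}, the right Kan extension $f_*\Fr Z$ is free on
 a diagram of $p$-finite spaces over $X'$. Thus $\sigma$ is a composite
 of equivalences
 \[ K(\lim_{X'}f_*\Fr Z)\to\lim_{X'}K(f_*\Fr Z)\to\lim_{X'}f_*PZ.
    \qedhere \]
\end{proof}

\begin{lemma}\label{lem-Cp}
 The space $BC_p$ is good.
\end{lemma}
\begin{proof}
 For any $C_p$-space $Z$ we have $D(BC_p,Z)=Z^{hC_p}\amalg Z_{hC_p}$,
 naturally in $Z$. Let $\nu\colon(PZ)_{hC_p}\to(PZ)^{hC_p}$ be the second
 component of $\sigma$. The source of $\nu$ is left Kan extended from
 the free orbit $Z=C_p$, on which $(PZ)^{tC_p}$ vanishes. So $\nu$ is the
 composite of a natural endomorphism of $(PZ)_{hC_p}$ with the norm map.
 When $Z=C_p$, both $\nu$ and the norm send the generator to the sum of
 the $p$ points. The endomorphism is thus an equivalence in this case,
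 and so in all cases. It follows that $\sigma$ is an equivalence if and
 only if the composite
 \[ P(Z^{hC_p})\to(PZ)^{hC_p}\to(PZ)^{tC_p} \]
 is an equivalence. If $Z=W^p$ with the cyclic action, this composite is
 the completed Tate diagonal of $\Sigma^\infty W_+$
 by~\cite[Lemma IV.3.1]{NS}, so it is an equivalence.

 Now let $Z$ be any $p$-finite $C_p$-space, and put
 $Z^j=\Map(C_p^{j+1},Z)$ with the conjugation action. This is a
 cosimplicial $C_p$-space whose totalisation is $\Map(EC_p,Z)\simeq Z$.
 As $C_p^{j+1}$ is a free $C_p$-set, each $Z^j$ has the form $W^p$, so
 $\sigma$ is an equivalence for $Z^j$. We have
 $\Tot((Z^\bullet)^{hC_p})=Z^{hC_p}$ because limits commute with limits.
 We also have $\Tot(Z^\bullet_{hC_p})=Z_{hC_p}$, as we see by totalising
 the fibrations $Z^j\to Z^j_{hC_p}\to BC_p$. Lemma~\ref{lem-tot} applies
 to both of these cosimplicial spaces, and to $Z^\bullet$ itself. It
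 shows that the map $\sigma$ for $Z$ is the totalisation of the maps
 $\sigma$ for the spaces $Z^j$.
\end{proof}

\begin{lemma}\label{lem-BkCp}
 The space $X=B^kC_p$ is good for all $k\geq 2$.
\end{lemma}
\begin{proof}
 Write $X=|X_\bullet|$, where $X_j=(B^{k-1}C_p)^j$. By induction and
 Lemma~\ref{lem-extension}, each $X_j$ is good. Let $Z$ be a diagram of
 $p$-finite spaces on $X$, and use the same letter for its pullback to
 $X_j$. We have
 \[ \lim_XPZ=\Tot\lim_{X_\bullet}PZ=\Tot K(\lim_{X_\bullet}\Fr Z). \]
 The trivial covering contributes a summand $\Gamma^j=\lim_{X_j}Z$ to
 $D(X_j,Z)$, and these form a cosimplicial space. As $X$ is simply
 connected, we have $D(X,Z)=\lim_XZ=\Tot\Gamma^\bullet$. Let $Q^\bullet$
 be the cofibre of $P\Gamma^\bullet\to K(\lim_{X_\bullet}\Fr Z)$. By
 Lemma~\ref{lem-tot}, it suffices to prove that $\Tot Q^\bullet=0$. If
 $k>2$ then $X_j$ is simply connected, so $Q^j=0$.

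 Suppose that $k=2$, so $X_j=BV_j$ with $V_j=C_p^j$. Let $\Omega^j$ be
 the set of subgroups of $V_j$. By taking preimages we make
 $\Omega^\bullet$ a cosimplicial set, with base point $V_\bullet$. The
 group $\pi_tQ^j$ is a direct sum indexed by $\Omega^j$, in which the
 summand at the base point is zero. The cosimplicial operators respect
 this grading, because the pullback of the covering $BH\to BV_j$ along a
 homomorphism $\phi$ is a disjoint union of copies of $B\phi^{-1}H$.

 It follows that $N_\bullet=\Hom(\pi_tQ^\bullet,\Q/\Z)$ is a module over
 the simplicial ring $A_\bullet$ of functions $\Omega^\bullet\to\Z$. Let
 $J_\bullet$ be the ideal of functions vanishing at the base point. Each
 $J_j$ is a summand of $A_j$, and $J_j\otimes_{A_j}N_j=N_j$. Thus $N$ is
 equivalent to the derived tensor product $J\otimes^L_AN$. But $J_0=0$,
 so $\pi_0J=0$. By the K\"unneth spectral
 sequence~\cite[Section II.6]{Qu}, if $\pi_iN=0$ for $i<r$ then
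 $\pi_r(J\otimes_A^LN)=0$. So $\pi_*N=0$ by induction. This means that
 the spectral sequence of $Q^\bullet$ has $E_2=0$, and therefore
 $\Tot Q^\bullet=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-segal}]
 Any $p$-finite space is built from a finite set by fibrations with
 fibres of the form $B^kC_p$, so it is good. It remains to remove the
 assumption that the values of $Z$ are $p$-finite.

 Suppose first that their fundamental groups are $p$-groups. Then
 $p$-completion gives a map $Z\to Z'$ to a diagram of $p$-finite spaces.
 Its fibres are simply connected, with homotopy groups of order prime to
 $p$. The same is true of the fibres of $D(X,Z)\to D(X,Z')$, because a
 $p$-finite space has no higher cohomology with coefficients of order
 prime to $p$. So neither side of $\sigma$ changes when we replace $Z$ by
 $Z'$.

 In general, let $E$ be the total space of $Z$. Choose a covering
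 $E'\to E$ that corresponds to a Sylow $p$-subgroup of the fundamental
 group over each component. Let $Z'$ be the diagram of fibres of
 $E'\to X$. Its fundamental groups are $p$-groups, by the long exact
 sequence. Taking preimages and then projecting gives maps of diagrams
 $\Fr Z\to\Fr Z'\to\Fr Z$, with composite $e$ say. It is enough to show
 that $e$ induces an equivalence on both sides of $\sigma$, for then
 $\sigma_Z$ is a retract of $\sigma_{Z'}$.

 On each $PZ_x$, the map $e$ is the transfer followed by the projection
 for a covering of degree prime to $p$, so it is a mod $p$ homology
 isomorphism. On $\Fr D(X,Z)$, it sends $Y\to E$ to the sum of the
 components of $Y\times_EE'$. These have degree over $X$ at least that
 of $Y$, with equality just for those that give lifts $Y\to E'$. So $e$
 acts on $PD(X,Z)$ by a triangular matrix. The diagonal entries are the
 transfer followed by the projection for the coverings
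 \[ \Map_X(Y,E')_{h\Aut(Y/X)}\to\Map_X(Y,E)_{h\Aut(Y/X)}. \]
 Each fibre here is the fixed set of the $p$-group $\pi_1Y$ acting on a
 set of order prime to $p$, so it has order prime to $p$. The diagonal
 entries are therefore equivalences.
\end{proof}

\begin{corollary}\label{cor-acyclic}
 Let $W$ and $Z$ be $\pi$-finite, with $W$ $m$-connected and $Z$
 $m$-truncated for some $m\geq 1$. Then $PZ\to(PZ)^W$ is an equivalence.
\end{corollary}
\begin{proof}
 We may replace $W$ by its $p$-completion, and then
 $D(W,Z)=\Map(W,Z)=Z$.
\end{proof}

\begin{corollary}\label{cor-circle}
 Theorem~\ref{thm-segal} also holds for the constant diagram
 $Z=K(\C^\times,2)$, where $\C^\times$ is discrete.
\end{corollary}
\begin{proof}
 The exponential sequence gives a mod $p$ homology isomorphism
 $Z\to K(\Z,3)$, and thus compatible maps $Z\to Z_r=K(\Z/p^r,3)$ with
 $H^*(Z;\Fp)=\colim_rH^*(Z_r;\Fp)$. For a connected $p$-finite space $Y$
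 we have $\Map(Y,Z)=Z\times\Map_*(Y,Z)$, and similarly for $Z_r$. The
 homotopy groups of $\Map_*(Y,Z)$ are the finite $p$-groups
 $\widetilde H^{3-i}(Y;\Z)$, and these map pro-isomorphically to the
 towers $\widetilde H^{3-i}(Y;\Z/p^r)$. Thus the cohomology of
 $\Map(Y,Z)$ is the colimit of that of the spaces $\Map(Y,Z_r)$. This
 remains true on taking homotopy orbits for a finite group. By
 Lemma~\ref{lem-cochains}, the map $\sigma$ for $Z$ is the limit of the
 maps $\sigma$ for the spaces $Z_r$.
\end{proof}

\section{Burnside spectra}
\label{sec-burnside}

Let $\CD$ be a small category with colimits indexed by the spaces in
$\CP_m$. Restriction and left Kan extension make
$X\mapsto\Fun(X,\CD)^\simeq$ a functor from $\Span(\CP_m)$ to monoids,
where addition is the coproduct. This is natural for functors that
preserve these colimits. It is lax symmetric monoidal if $\CD$ has a
symmetric monoidal structure preserving these colimits in each variable;
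see~\cite[Section 2.4]{Yu} and~\cite[Section 5]{BMS}. Yuan's sphere is
obtained by taking $\CD$ to be the category of finite sets and applying
$K$. We will use larger categories, and apply $\hK$.

\begin{definition}
 We say that $\CD$ is \emph{tame} if
 \begin{itemize}
  \item[(a)] the monoid $\CD^\simeq$ lies in $\CF$; and
  \item[(b)] for each atom $c$ and each connected $X\in\CP_m$, there are
   only finitely many atoms $d$ such that $c$ is a summand in the colimit
   of some diagram $X\to\CD$ whose values are equivalent to $d$.
 \end{itemize}
\end{definition}

\begin{proposition}\label{prop-burnside}
 If $\CD$ is tame, then the formula
 $(\bB\CD)(X)=\hK(\Fun(X,\CD)^\simeq)$ defines an object
 $\bB\CD\in\CU_m$. This is natural for functors that preserve
 $\CP_m$-indexed colimits and are proper on $\CD^\simeq$. If $\CD$ is
 symmetric monoidal as above, and each atom occurs in only finitely many
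 products of two atoms, then $\bB\CD$ is a commutative ring.
\end{proposition}
\begin{proof}
 Write $\CD^\simeq=\Fr Z$, so that $\Fun(X,\CD)^\simeq=\Fr D(X,Z)$. An
 atom of this monoid has the form $q_!\xi$, where $q\colon Y\to X$ is a
 connected covering and $\xi$ maps $Y$ to some component $Z_d$. Call $d$
 its \emph{colour}. By Lemma~\ref{lem-limit}, the atoms of any one
 colour form a $\pi$-finite space. So the monoid lies in $\CF$, and
 properness of maps can be checked by looking at colours.

 Restrictions preserve colours, so they are proper. Now let
 $f\colon X\to X'$, and suppose that an atom of colour $c$ occurs in
 $f_!q_!\xi$. Then $c$ is a summand in the colimit of $\xi$ over some
 component of some fibre of $fq$. For fixed $f$ only finitely many
 spaces arise as such components, so~(b) leaves finitely many
 possibilities for the colour of $\xi$. Thus $f_!$ is proper. Under the
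 stated hypotheses, the maps induced by functors and the external
 products are also proper, as we see by restricting to points. We can
 therefore apply Lemma~\ref{lem-hK}.

 It remains to check the Segal condition. For a finite set $T$ of atoms,
 the projection $\Fr Z\to\Fr Z_T$ induces the projection of $(\Fr Z)^X$
 onto the atoms with colours in $T$. These sets of atoms are finite and
 cofinal. So the Segal map is the limit over $T$ of the maps
 $K((\Fr Z_T)^X)\to(PZ_T)^X$, which are equivalences by
 Theorem~\ref{thm-segal}.
\end{proof}

\section{The range of duality}
\label{sec-range}

For a $\pi$-finite space $A$, let $\CD_A$ be the category of spaces
$Y\in\CP_m$ equipped with a map to $A$. It has $\CP_m$-indexed colimits,
given by total spaces. The monoid $\CD_A^\simeq$ is free on
$\coprod_F\Map(F,A)_{h\Aut(F)}$, where $F$ runs over the connected
spaces in $\CP_m$. If $X$ is connected and $Y$ is the colimit of a
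diagram on $X$ with connected value $F$, then $Y$ is connected and $F$
is the fibre of a map $Y\to X$. There are only finitely many homotopy
classes of such maps, so $\CD_A$ is tame. Maps $A\to A'$ induce proper
functors.

\begin{proposition}\label{prop-faithful}
 Let $1\leq m\leq\infty$ and $X,X'\in\CP_m$. The maps $LX\to LX'$ in
 $\CU_m$ given by the inequivalent spans $X\leftarrow Y\to X'$ with $Y$
 connected are linearly independent over $\Z_p$.
\end{proposition}
\begin{proof}
 Put $M=\bB\CD_{X'}$. The group $[LX,M]=\pi_0M(X)$ is a product of copies
 of $\Z_p$ indexed by these spans. The identity span of $X'$ gives a map
 $LX'\to M$. Its composite with the map given by $Y$ is the generator
 indexed by $Y$.
\end{proof}

Thus the Mackey formula, additivity and functoriality account for all
universal linear relations between generalised transfers of $p$-finite
spaces.

From now on in this section we take $1\leq m<\infty$. Let
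$\CD'_A\subset\CD_A$ consist of those $Y$ for which $\pi_m(Y,y)$ is
nontrivial for every $y\in Y$. If $F\to Y\to X$ is a fibration with $X$
$m$-truncated, then $\pi_mF\to\pi_mY$ is injective. So $\CD'_A$ is closed
under $\CP_m$-indexed colimits, and is tame. Let $M_A\in\CU_m$ be the
cofibre of $\bB\CD'_A\to\bB\CD_A$, and put $M=M_1$. Then $M_A$ is a
functor of $A$, and
\begin{equation}\label{eq-M}
 UM_A=\prod_FP\bigl(\Map(F,A)_{h\Aut(F)}\bigr),
\end{equation}
where $F$ now runs over the connected spaces in $\CP_{m-1}$.

\begin{lemma}\label{lem-cohomology}
 For any $\pi$-finite space $X$, the map $M^{\tau_mX}\to M^X$ is an
 equivalence.
\end{lemma}
\begin{proof}
 The spectrum $UM$ is a product of spectra $PB\Aut(F)$. As $F$ is
 $(m-1)$-truncated, the space $B\Aut(F)$ is $m$-truncated. Now apply
 Corollary~\ref{cor-acyclic} to the fibres of $X\to\tau_mX$.
\end{proof}

\begin{lemma}\label{lem-homology}
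 For $\pi$-finite spaces $A$, the spectrum $PA$ is a natural retract of
 $U(LA\wedge M)$.
\end{lemma}
\begin{proof}
 Note that $LA\wedge M=\colim_AM$. Consider the natural maps
 \[ PA\to\colim_AUM\to U(\colim_AM)\to UM_A\to PA. \]
 The first comes from the inclusion of the factor $F=1$ in $UM$. The
 next two are assembly maps, and the last is the projection onto the
 factor $F=1$ in~\eqref{eq-M}. The composite is the identity when $A=1$.
 As $PA=\colim_AP1$, it is always an equivalence.
\end{proof}

\begin{theorem}\label{thm-range}
 Let $1\leq m<\infty$, and let $X$ be a $\pi$-finite space. The following
 are equivalent.
 \begin{itemize}
  \item[(a)] The coring structure on $LX\in\CU_m$ given by the diagonal
   extends to a Frobenius structure.
  \item[(b)] The object $LX\in\CU_m$ is dualisable.
  \item[(c)] The map $X\to\tau_mX$ is a mod $p$ homology isomorphism.
 \end{itemize}
 If $X$ is $p$-finite, they hold if and only if $X$ is $m$-truncated.
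\end{theorem}
\begin{proof}
 Mapping spectra in $\CU_m$ are $p$-complete, so~(c) implies that
 $LX\simeq L\tau_mX$ as corings. This gives~(a), which implies~(b).

 Assume~(b), and let $Q$ be the cofibre of $LX\to L\tau_mX$. This is
 dualisable, with dual $Q^\vee$ say. Lemma~\ref{lem-cohomology} says that
 $Q^\vee\wedge M=F(Q,M)=0$. As $Q$ is a retract of
 $Q\wedge Q^\vee\wedge Q$, we have $Q\wedge M=0$. By
 Lemma~\ref{lem-homology}, the map $PX\to P\tau_mX$ is a retract of an
 equivalence, which proves~(c). The last claim holds because $p$-finite
 spaces are $p$-complete.
\end{proof}

\begin{corollary}
 For every prime $p$ and every $1\leq m<\infty$, the stable, $p$-local,
 presentably symmetric monoidal category $\CU_m$ is $m$-semiadditive but
 not $(m+1)$-semiadditive. In particular,
 \cite[Conjecture 1.1.5]{CSY1} is false, and it remains false if
 $1$-semiadditivity is strengthened to $m$-semiadditivity for any finite
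 $m$.
\end{corollary}
\begin{proof}
 Otherwise $LB^{m+1}C_p$ would be dualisable.
\end{proof}

\begin{remark}\label{rem-free-orbits}
 When $m=1$ we have $UM=\hS$, and $\pi_0M(BG)$ is the $p$-completed
 Burnside ring. The transfer along $BG\to 1$ sends $G/H$ to the class of
 $BH$, which is zero unless $H$ is trivial, so it counts free orbits.
 Here the obstruction can be seen directly. If the structure extended to
 $2$-truncated spaces, the transfer $M(1)\to M(B^2C_p)$ would be split
 injective. Restriction to the base point is an equivalence
 $M(B^2C_p)\to M(1)$, but the composite of these two maps is
 $|BC_p|=0$.
\end{remark}

\section{Heights}
\label{sec-heights}

We next keep all $\pi$-finite spaces, and vary the coefficients instead.

\begin{theorem}\label{thm-heights}
 For each $1\leq n\leq\infty$ there is a commutative ring
 $B_n\in\CU_\infty$ of height $n$ with
 \[ UB_n=\prod_FPB\Aut(F), \]
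 where $F$ runs over the connected spaces in $\CP_{n-1}$. For every
 $\pi$-finite space $X$, the module $B_n\wedge LX$ is a Frobenius object
 over $B_n$. If $X$ is $p$-finite, then $\pi_0B_n(X)$ is a product of
 copies of $\Z_p$, indexed by the connected spaces $Y$ over $X$ with
 fibres in $\CP_{n-1}$. The inner product is given on generators by
 \[ (Y,Y')=[\tau_{n-1}(Y\times_XY')]\in\pi_0UB_n. \]
\end{theorem}
\begin{proof}
 The category $\CP_{n-1}$ has all $p$-finite colimits, given by applying
 $\tau_{n-1}$ to the total space. (For $n=\infty$ there is no
 truncation.) The cartesian product preserves these in each variable.
 The monoid $\CP_{n-1}^\simeq$ is free on $\coprod_FB\Aut(F)$. If a
 diagram on a connected space $X$ has connected value $F$ and colimit
 $Y$, then $Y$ is connected and
 \[ |\pi_iF|\leq|\pi_iY|\,|\pi_{i+1}X|\qquad\text{for all }i\geq 1. \]
 For given $X$ and $Y$ this leaves finitely many possibilities for $F$,
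 so $\CP_{n-1}$ is tame. Similarly, a connected $p$-finite space has only
 finitely many factors up to equivalence. Thus
 Proposition~\ref{prop-burnside} gives a commutative ring
 $B_n=\bB\CP_{n-1}$, and all claims apart from the height follow from the
 construction.

 The map $v=|B^kC_p|$ on $UB_n$ is induced by the functor
 $F\mapsto\tau_{n-1}(F\times B^kC_p)$. For $k=n<\infty$ this is the
 identity. For $k=0$ we have $v=p$, and $UB_n$ is $p$-complete. For
 $0<k<n$, put $\|F\|=\prod_i|\pi_iF|$, and filter $\pi_tUB_n$ by the
 subproducts on which $\|F\|\geq p^s$. This filtration is complete and
 separated, and $v$ raises it by one. So both $\lim$ and $\lim^1$ vanish
 on the tower obtained by iterating $v$. As $U$ preserves limits and
 reflects equivalences, $B_n$ is $v$-complete.
\end{proof}

The ring $B_1$ is Yuan's sphere.

\begin{corollary}
 For every $1\leq n<\infty$, the canonical functor $\CZ_n\to\Sp_{T(n)}$
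 is not an equivalence. Moreover $\CZ_\infty\neq 0$, so a stable
 presentable $\infty$-semiadditive category can have nonzero objects of
 infinite height.
\end{corollary}
\begin{proof}
 The factor $F=1$ makes $\hS$ a retract of $UB_n$. So $B_n$ is not
 annihilated by any nonzero finite $p$-local spectrum, whereas the finite
 spectra of type $n+1$ annihilate the whole $T(n)$-local category.
\end{proof}

\section{Two-vector spaces}
\label{sec-two}

At height two there is a much smaller example, which comes from
categorifying the pairing $\dim(V\otimes W)^G$. The connection between
$2$-representations and height two character theory goes back to Ganter
and Kapranov~\cite{GK}, and that between $K(\Z,n+1)$ and Morava
$E$-theory was studied by Westerland~\cite{We}.

Let $\Vect$ be the category of finite-dimensional complex vector spaces,
with no topology. Among small, idempotent complete, additive,
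$\C$-linear categories, let $\CV$ be the full subcategory on those
equivalent to $\Vect^k$ for some $k\geq 0$. It is closed under tensor
products. An automorphism of $\Vect^k$ is a permutation of the factors,
and the automorphism group of the identity functor is $(\C^\times)^k$.
Thus $\CV^\simeq=\Fr K(\C^\times,2)$.

The category $\CV$ is closed under $p$-finite colimits. Indeed, by
Lemma~\ref{lem-limit} it suffices to consider a diagram
$\alpha\colon Y\to K(\C^\times,2)$ with $Y$ connected. The colimit is the
category of finitely generated projective modules over the
$\alpha$-twisted group algebra of the loop group of $Y$. This algebra is
zero if $\alpha$ is nontrivial on $\pi_2Y$. Otherwise it is an ordinary
twisted group algebra of $\pi_1Y$, which is semisimple.

\begin{definition}
 We put $R(X)=K(\Fun(X,\CV)^\simeq)$. This is a lax symmetric monoidal
 functor on $\Span(\CP_\infty)$. It satisfies the Segal condition by
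 Corollary~\ref{cor-circle}, so it is a commutative ring in $\CU_\infty$.
\end{definition}

We have $UR=PK(\Z,3)$ and $\pi_0UR=\Z_p$. For a finite $p$-group $G$, the
ring $\pi_0R(BG)$ is the $p$-completed Grothendieck ring of actions of
$G$ on objects of $\CV$. The inner product of two actions is the number
of simple equivariant objects in their tensor product. The description
of colimits above gives $|BC_p|=p$ and $|B^2C_p|=1$, so every $R$-module
has height two.

We first show that this structure refines Strickland's.

\begin{proposition}\label{prop-lift}
 There is a height two Morava $E$-theory $E$, with algebraically closed
 residue field, and a ring map $R\to E$ in $\CU_\infty$. Thus the
 Frobenius object $E\wedge LX$ is obtained from $R\wedge LX$ by base
 change, for every $\pi$-finite space $X$. For finite $p$-groups $G$ the
 ring maps $\pi_0R(BG)\to E^0BG$ preserve inner products and all
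 generalised transfers.
\end{proposition}
\begin{proof}
 Write $\bK$ for algebraic $K$-theory. We use~\cite[Theorem A]{BMCSY}:
 on small, idempotent complete, $L_n^f$-local stable categories, the
 functor $L_{T(n+1)}\bK$ preserves limits and colimits indexed by
 $p$-finite spaces.

 Let $\CE$ be the category of dualisable $K(1)$-local modules over the
 ring $L_{T(1)}\bK(\C)$, which is $KU_p$ by~\cite{Sus}. Equivalently,
 $\CE$ is the category of perfect $KU_p$-modules. Passing to bounded
 complexes and applying $L_{T(1)}\bK$ gives a lax symmetric monoidal
 functor $\CV\to\CE$. It is symmetric monoidal because every object of
 $\CV$ is a sum of copies of the unit. It preserves $p$-finite colimits
 by the case $n=0$ of the quoted theorem. We thus obtain a map of lax
 symmetric monoidal functors on spans
 \[ R(X)\to R'(X)=L_{T(2)}\bK(\Fun(X,\CE)). \]
 By the case $n=1$, the functor $R'$ satisfies the Segal condition.
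 By~\cite[Theorems D and E]{BSY}, the ring $UR'=L_{T(2)}\bK(KU_p)$ is
 nonzero, and so admits an $E_\infty$ map to some $E$ as in the
 statement. This lifts to $\CU_\infty$ by
 Proposition~\ref{prop-U}(d).
\end{proof}

We now recall the Fourier transforms of~\cite{BCSY}. Let $R$ be, for the
moment, any commutative ring in $\CU_\infty$, and let
$\omega\colon\Sigma^nH\Fp\to(UR)^\times$ be a map of spectra. Let $N$ be
an $H\Fp$-module with finite homotopy groups lying in degrees $0$ to $n$.
Put $A=\Omega^\infty N$ and
$A'=\Omega^\infty\Hom_{\Fp}(N,\Sigma^nH\Fp)$. Evaluation followed by
$\omega$ gives a class $\kappa\in\pi_0R(A\times A')$, which classifies a
map of $R$-modules
\[ R\wedge LA\to R^{A'}. \]
One calls $\omega$ an \emph{orientation} if all these maps are
equivalences. Schlank's conjecture~\cite[Section 1.1]{My} says that
$\Sp_{T(n)}$ is initial among the stable, $p$-local, presentably
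symmetric monoidal, $\infty$-semiadditive categories of height $n$ whose
unit has a faithful commutative algebra with an orientation.

\begin{theorem}\label{thm-fourier}
 The ring $R$, with $UR=PK(\Z,3)$, has an orientation of height two.
 Schlank's conjecture is therefore false for $n=2$, at every prime.
\end{theorem}
\begin{proof}
 The invertible objects of $\CV$ form the spectrum $\Sigma^2H\C^\times$,
 so a primitive $p$'th root of unity gives a map
 $\omega\colon\Sigma^2H\Fp\to(UR)^\times$. The transform for a direct sum
 of modules is the smash product of the transforms. It thus suffices to
 treat $A=B^kC_p$ and $A'=B^{2-k}C_p$, for $0\leq k\leq 2$.

 Let $\pi\colon A\times A'\to A$ be the projection, and
 $\zeta\colon 1\to A$ the base point. We claim that
 \begin{equation}\label{eq-fourier}
  \pi_!\kappa\simeq\zeta_!\Vect\qquad\text{in }\Fun(A,\CV).
 \end{equation}
 If $k=0$, the value of $\pi_!\kappa$ at $a\in C_p$ is the colimit of a
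 diagram $B^2C_p\to K(\C^\times,2)$ that is trivial on $\pi_2$ only for
 $a=0$. This is $\Vect$ for $a=0$, and zero otherwise. If $k=1$, then
 $\pi_!\kappa$ is the category of representations of $\pi_1A'$, on which
 $\pi_1A$ acts by tensoring with characters. The action on simple objects
 is free and transitive, so this is induced from the trivial subgroup. If
 $k=2$, then Lemma~\ref{lem-limit} shows that diagrams $A\to\CV$ are
 classified by finite sums of characters of $\pi_2A$. Each character
 occurs once in $\pi_!\kappa$. The value of $\zeta_!\Vect$ is the category
 of modules over $\C[\pi_2A]$, with $\pi_2A$ acting by multiplication, so
 each character occurs once here also. This proves~\eqref{eq-fourier}.

 The objects $LA$ and $LA'$ are self-dual, so $R$-module maps between
 $R\wedge LA$ and $R\wedge LA'$ are given by kernels. Composition is
 convolution, and the identity has kernel $\psi_!(1)$, where $\psi$ is the
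 diagonal. Let $\delta\colon A\times A\to A$ be the difference map. By
 bilinearity, the convolution of $\kappa$ with $\kappa^{-1}$ over $A'$ is
 $\delta^*\pi_!\kappa=\delta^*\zeta_!(1)$. The fibre of $\delta$ is the
 diagonal, so this is $\psi_!(1)$ by the Mackey formula, just as
 in~\cite[Proposition 8.11]{St}. The same argument applies with $A$ and
 $A'$ exchanged. So the transform is an equivalence.

 The category of $R$-modules in $\CU_\infty$ thus has all the properties
 in the conjecture. If it received a colimit-preserving symmetric
 monoidal functor from $\Sp_{T(2)}$, then finite spectra of type three
 would annihilate $R$. This is impossible, as $\hS$ is a retract of $UR$.
\end{proof}

The equivalence~\eqref{eq-fourier} is a small instance of the
categorified Fourier transforms of~\cite[Section 5]{BCSY}. The new point
is that it descends to a connective spectrum satisfying the Segal
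condition.

\section{Warnings}
\label{sec-warnings}

The categories $\CU_m$ are not localisations of the category of spectra.
For example, $B_1$ and the object of Remark~\ref{rem-free-orbits} give
two different objects of $\CU_1$ with underlying spectrum $\hS$. So there
is no conflict with the classification in~\cite[Theorem B]{CSY1} of the
$1$-semiadditive localisations with respect to ring spectra. We do not
know whether a general Bousfield localisation can be $1$-semiadditive
without being $2$-semiadditive. We also have not computed the unit of
$\CU_m$; Proposition~\ref{prop-faithful} gives only a lower bound.

The self-duality of $B_n\wedge LX$ and $R\wedge LX$ holds in $\CU_\infty$.
There need be no K\"unneth isomorphism on homotopy groups, so the induced
pairing on $\pi_0$ need not be perfect. Already for $B_1$, the pairing on
the Burnside ring of $G$ factors through the rational representation
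ring, and so is degenerate unless $G$ is cyclic.

Finally, Proposition~\ref{prop-lift} and Theorem~\ref{thm-fourier} are
proved only at height two. Above that height one could try higher vector
spaces in place of $\CV$, but our method would need finiteness theorems
for their automorphism spaces, which we have not proved. At height one
the method does not apply, because $\Vect^\simeq$ is not a free monoid.
For that case of Schlank's conjecture, see the evidence in~\cite{My},
which also reports unpublished work of Burklund.

\end{document}
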